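\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\DD}{\mathcal D}
\newcommand{\PP}{\mathcal P}
\newcommand{\hh}{\mathfrak h}
\newcommand{\zz}{\mathfrak z}
\newcommand{\mm}{\mathfrak m}
\newcommand{\bT}{\mathbf T}
\newcommand{\Jt}{J^{\mathrm t}}
\newcommand{\Jx}{J^{\mathrm x}}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\aver}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[The continuum limit of honeycomb colourings]{Conserved currents and the continuum limit of honeycomb colourings}
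\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the two-component height function of uniform three-colourings of the edges of the honeycomb lattice converges to a Gaussian free field, with the stiffness predicted by the Coulomb gas. The same holds, with $n-1$ components, for the rational $\mathfrak{sl}_n$ vertex model, for every $n$. The currents of these models obey only half of the Cauchy--Riemann equations on the lattice. We show that the other half holds in the continuum limit.
\end{abstract}

\maketitle

\section{Introduction}
A conserved current of a two-dimensional lattice model gives one linear relation per plaquette. Ikhlef, Weston, Wheeler and Zinn-Justin~\cite{IWWZ} showed that the discretely holomorphic observables of loop models arise in this way, from the currents that Bernard and Felder~\cite{BF} attach to a quantum group. They also identified what separates such a relation from a proof of conformal invariance like Smirnov's for the Ising model~\cite{Smi}. Holomorphicity requires the dual current to be conserved as well, and the algebra does not provide this. The gap is already visible for the local currents of the Cartan subalgebra. Their conservation says that a height function exists, and the dual law would say that it is harmonic.

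For scalar heights much is now known. Convergence to the Gaussian free field was proved for dominoes in~\cite{Ken} and for weakly interacting dimers in~\cite{GMT}. For the six-vertex model it was proved by Duminil-Copin, Kozlowski, Lammers and Manolescu~\cite{DKLM} when $-1\le\Delta\le-\frac12$, and in~\cite{OAI} when $-1\le\Delta<1$. See also~\cite{ADHLM}, and~\cite{OAIFK} for the associated loops.

The basic example with a vector-valued height is Baxter's model of proper three-colourings of the edges of the honeycomb lattice~\cite{Bax}. It is equivalent to four-colourings of the vertices of the triangular lattice, to the three-state Potts antiferromagnet on the kagome lattice at zero temperature, and to the fully packed loop model with loop weight $2$. Reshetikhin~\cite{Res} related it to an $R$-matrix of $\mathfrak{sl}_3$. Huse and Rutenberg~\cite{HR} and Kondev and Henley~\cite{KH} predicted that its height becomes a two-component free field, with the stiffness of the $SU(3)$ Wess--Zumino--Witten model at level one. Affleck~\cite{Aff} had made the corresponding prediction for Sutherland's spin chains~\cite{Sut}. We prove the prediction for the colouring model and for its analogues of every rank.

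Fix $n\ge2$ and $0<u_0\le1$ with $u_0<n/2$, and put
\[
v=2\pi/n,\qquad \alpha=vu_0 .
\]
Colour the edges of the square lattice with $1,\dots,n$. A vertex with colours $a,b,a',b'$ on its left, bottom, right and top edges has weight
\begin{equation}\label{eq:weights}
\begin{cases}
1-u_0&\text{if }a=b=a'=b',\\
u_0&\text{if }a=a'\ne b=b',\\
1&\text{if }a=b'\ne b=a',
\end{cases}
\end{equation}
and weight $0$ otherwise. Take a torus of width $L\in2n\Z$ and height $M\in n\Z$. Require each row of vertical edges to be \emph{balanced}, that is, to contain each colour $L/n$ times. Let $M\to\infty$, and let $\mathbf P$ be any limit point of the resulting measures as $L\to\infty$.

Let $\hh$ be the space of real traceless diagonal $n\times n$ matrices. The height $h$ is an $\hh$-valued function on the faces $(x,y)\in\Z^2$, defined up to a constant. It increases by $E_{aa}-\frac1n$ across an edge of colour $a$, crossed from left to right or from top to bottom. We draw the lattice with rhombi of angle $\alpha$, and set
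\[
h^\delta(z)=h(\lfloor x/\delta\rfloor,\lfloor y/\delta\rfloor)\quad\text{for }z=x-ye^{-i\alpha},
\qquad h^\delta(\varphi)=\int\tr(\varphi\,h^\delta)\,d^2z .
\]

\begin{theorem}\label{th:gff}
Let $\varphi\in C_c^\infty(\C,\hh)$ have integral zero. Under $\mathbf P$, as $\delta\to0$, the variable $h^\delta(\varphi)$ converges in law, together with its second moment, to a centred Gaussian variable of variance
\[
-\frac1{2\pi^2}\iint\tr\big(\varphi(z)\varphi(z')\big)\log|z-z'|\,d^2z\,d^2z' .
\]
\end{theorem}

For $n=3$ and $u_0=1$, split each vertex into two trivalent vertices, one of which carries the left and bottom edges, and give the new edge the third colour. This identifies \eqref{eq:weights} with the uniform measure on honeycomb colourings. The faces sit at the points $x+ye^{i\pi/3}$ of the regular triangular lattice. If the height steps are rescaled to unit length, the limit has action $\frac\pi3\int|\nabla h|^2$, which is the predicted value. For $n=2$ the theorem is the case $\Delta=-1$ of~\cite{DKLM}. We know of no earlier continuum limit for these height functions when $n\ge3$.

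The dual conservation law holds against arbitrary microscopic observables in a half-plane.

\begin{theorem}\label{th:dual}
Let $\psi\in C_c^\infty(\{\Im z<0\},\hh)$. If $\mathcal O_\delta$ is any function of the height differences in $\{y\ge0\}$ with $\mathbf E|\mathcal O_\delta|^2\le1$, then $\mathbf E[h^\delta(\Delta\psi)\,\mathcal O_\delta]\to0$ as $\delta\to0$.
\end{theorem}

The proof has three stages. First, the conservation law defines a spectral measure for the height, and we show that it is invariant under imaginary shifts of the spectral parameter. This gives the dual law on the ground state. Next, we turn the dual law into a Ward identity for bounded operators, which gives Gaussian statistics without any estimate on higher moments. Finally, the same identity for an $SU(2)$ subgroup forces the stiffness, in suitable units, to be an integer, while a sum rule places it in $(0,\frac32]$. We use no correlation inequalities and no determinant formulas for scalar products.

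Several ideas come from earlier work. Harmonicity is deduced from a symmetry of a spectral measure in~\cite{DKLM}. For the six-vertex model, \cite{OAI} describes the limiting eigenvalues as inner functions, and the stiffness as the mass of the spectral measure transverse to the shifts. Our first stage arrives at the same picture by a different route. We also use versions of the Yang--Yang action~\cite{YY}, of the Pitaevskii--Stringari argument against symmetry breaking~\cite{PS}, of the Kipnis--Varadhan corrector~\cite{KV} built with Hastings' time filter~\cite{Has}, and of the integrality of the level for loop groups~\cite{PrS}.

In \S\ref{sec:vertex} we set up the transfer matrices and prove a locality property. Their eigenvalues for large $L$ are studied in \S\ref{sec:eigen}, and the spectral measure in \S\ref{sec:spectral}. The dual law and the stiffness are obtained in \S\ref{sec:dual}. Both theorems are proved in \S\ref{sec:continuum}, and \S\ref{sec:concl} lists what remains open.

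\section{Vertex models, transfer matrices and currents}\label{sec:vertex}
\subsection{Fused transfer matrices}
Let $V=\C^n$, let $P$ be the flip of $V\otimes V$, and let $S=\{0<\Re u<n/2\}$. For $1\le a<n$, let $C_a$ be the restriction of $P_{1,a+1}+\dots+P_{a,a+1}$ to $\bigwedge^aV\otimes V$. Its eigenvalues are $1$ and $-a$. With $a_\pm=(a\pm1)/2$, set
\[
R_a(u)=\frac{C_a+a_--u}{\kappa_a(u)},\qquad
\kappa_a(u)=n\,\frac{\Gamma(1+\frac{u-a_-}n)\,\Gamma(1-\frac{u-a_+}n)}{\Gamma(1-\frac{u+a_-}n)\,\Gamma(\frac{u+a_+}n)} .
\]
The function $\kappa_a$ has no zeros or poles in $\bar S$, grows there like $|u|$, and satisfies
\begin{gather*}
\kappa_a(u)\kappa_a(-u)=a_+^2-u^2,\qquad \kappa_a(\tfrac n2-u)=\kappa_{n-a}(u),\\
\kappa_1(u)\kappa_a(u+a_+)=(1+u)\,\kappa_{a+1}(u+\tfrac a2).
\end{gather*}
On $\bigwedge^aV\otimes V^{\otimes L}$ let $T_a(u)=R_{a,L}(u)\cdots R_{a,1}(u)$. For $X$ Hermitian and traceless, put
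\[
t_a(u)=\tr T_a(u),\qquad t_a^X(u)=\tr\big(XT_a(u)\big),
\]
where the trace is over $\bigwedge^aV$. We omit the index $a$ when it is $1$. Then
\[
t(0)=U,\qquad t^X(0)=X_1U,\qquad t'(0)=-UH,\qquad H=\sum_x\big(P_{x,x+1}+\kappa'(0)\big),
\]
where $U$ is the translation, $UX_xU^{-1}=X_{x+1}$.

The matrix $R_a(u)$ is unitary for $\Re u=0$. Under $(\bigwedge^aV)^*\cong\bigwedge^{n-a}V$, transposition in the first factor takes $X$ to $-X$ and $C_a$ to $1-C_{n-a}$, hence $R_a(u)$ to $-R_{n-a}(\frac n2-u)$. So the partial transpose of $T_a(u)$ is unitary for $\Re u=n/2$. By the Phragm\'en--Lindel\"of principle, for any number of sites,
\begin{equation}\label{eq:bound}
\text{the entries of $T_a(u)$ have operator norm at most $1$ for }u\in\bar S .
\end{equation}
Since $L$ is even, the same transposition gives
\begin{equation}\label{eq:adj}
t_a(u)^\dagger=t_{n-a}(\tfrac n2-\bar u),\qquad t_a^X(u)^\dagger=-t^X_{n-a}(\tfrac n2-\bar u).
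\end{equation}
By the Yang--Baxter equation, the operators $\tr(e^{sX}T_a(u))$ commute for fixed $s$~\cite{KRS}. Thus the $t_a(u)$ are commuting normal operators. The first order in $s$ is the conservation law of the local current, in the form
\begin{equation}\label{eq:cons}
[t_a^X(u),t_b(u')]+[t_a(u),t_b^X(u')]=0 .
\end{equation}

We need one fusion relation. Let $a\le n-2$, and label the factors of $V\otimes\bigwedge^aV\otimes V$ by $0,a,x$. Then
\[
(P_{0x}-u)(C_{ax}-1-u)=(C_{a0}-1)P_{0x}-u(P_{0x}+C_{ax}-1-u),
\]
and $C_{a0}-1$ is $-(a+1)$ times the projection on $\bigwedge^{a+1}V$. The product therefore preserves $\bigwedge^{a+1}V\otimes V$ and acts there as $-(1+u)(C_{a+1}-u)$. On the quotient it vanishes at $u=0$. So the operator in \eqref{eq:fusion} below has norm at most $(C|u|)^L$ near $u=0$. It is bounded on the closed strip by \eqref{eq:bound}, and the two-constants theorem gives
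\begin{equation}\label{eq:fusion}
\big\|t(u)\,t_a(u+a_+)-t_{a+1}(u+\tfrac a2)\big\|\xrightarrow[L\to\infty]{}0,\qquad 0<\Re u<\tfrac{n-a-1}2 .
\end{equation}

\subsection{From transfer matrices to colourings}\label{ssec:PF}
Multiply each balanced basis word by $-1$ to the power of its number of inversions. In $P-u$, each crossing of two different colours has weight $-u$ and changes this parity. Moving a letter from one end of the word to the other does not change it, because $L-L/n$ is even. In the new basis, $\kappa(u)^Lt(u)$ is therefore the row transfer matrix with weights $1-u,u,1$, and the off-diagonal entries of $H$ are nonpositive.

By the Perron--Frobenius theorem, $H$ has a unique positive unit ground state $\Om_L$ in the balanced sector. It is a singlet, since it overlaps the product of $L/n$ antisymmetric tensors. It is a joint eigenvector of the $t_a(u)$, and $U\Om_L=\Om_L$. For $0<u\le1$, its eigenvalue $\La^0(u)$ is the spectral radius of $t(u)$ in this sector.

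The matrix $t(u_0)$ is irreducible, even when $u_0=1$. Indeed, $\Om_L$ is a positive left and right eigenvector, so the communicating classes are closed, and the restrictions of $\Om_L$ to them span the leading eigenspace. Let $\mathcal C$ be the class of the word $b=(12\cdots n)^{L/n}$. Rows with at most one crossing show that $\mathcal C$ contains $Ub$ and every word obtained from $Ub$ by exchanging two neighbours. Let $\Om'$ be the restriction of $\Om_L$ to the complement of $\mathcal C$. Then $H\Om'$ is in the leading eigenspace and vanishes at $Ub$, so it vanishes on $\mathcal C$. Hence $\mathcal C$ is closed under exchanges of neighbours, and is the whole sector.

The period divides $n$, because $U^nb=b$. So the limit $M\to\infty$ exists, and the rows form a stationary Markov chain. For diagonal operators $A_j$ placed on rows $y_1\le\dots\le y_r$, the expectation of their product is
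\begin{equation}\label{eq:markov}
\aver{\Om_L,A_r\,\hat t^{\,y_r-y_{r-1}}\cdots A_2\,\hat t^{\,y_2-y_1}A_1\Om_L},\qquad \hat t=t(u_0)/\La^0(u_0).
\end{equation}

\subsection{Locality}
For imaginary $u$, an operator placed on the auxiliary line is absorbed by a long enough chain. We use this in the following form.

\begin{lemma}\label{lem:local}
\textup{(i)} There is a union $\NN$ of open discs, centred on $i\R$ and covering it, such that $\|t(-\bar u)^\dagger t(u)-1\|\to0$ locally uniformly in $\NN$ as $L\to\infty$.

\textup{(ii)} Let $\bT$ be the product of $T(u_1),\dots,T(u_r)$, with $r$ different auxiliary spaces and $u_j\in i\R$. If $Y$ is Hermitian on $V^{\otimes r}$, then $(\tr\bT)^\dagger\tr(Y\bT)$ is within $o(1)$ of a Hermitian operator, locally uniformly in the $u_j$.
\end{lemma}

\begin{proof}
Let $T$ have $k$ sites, and label its auxiliary space by $0$. Let $q_k(u)$ be the supremum of the distance from $T(u)^{-1}YT(u)$ to the operators acting trivially on $V_0$. Here $Y$ runs over the unit ball of $\operatorname{End}V_0\otimes B$, and $B$ over all matrix algebras. Then $q_k$ is continuous near $i\R$, $q_{k+l}\le q_kq_l$, and $q_1(0)=0$.

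Let $u,u'$ be imaginary. Conjugate $Y$ by the two sides of
\[
R_{00'}(u-u')\,T_0(u)\,T_{0'}(u')=T_{0'}(u')\,T_0(u)\,R_{00'}(u-u'),
\]
where the subscripts now label auxiliary spaces and all factors are unitary. On the left, $R_{00'}$ moves $Y$, up to an error $q_1(u-u')$, to an element of $\operatorname{End}V_{0'}\otimes B$ of norm at most $2$. This element commutes with $T_0$, and $T_{0'}$ moves it off $V_{0'}$ up to an error $2q_k(u')$. On the right, $T_{0'}$ commutes with $Y$, and $R_{00'}$ fixes the operators that are trivial on both auxiliary spaces. Hence
\[
q_k(u)\le q_1(u-u')+2q_k(u').
\]
If $q_k(u')\to0$ and $q_1(u-u')\le\frac12$, then $q_k(u)<1$ for some $k$, so $q_k(u)\to0$. Steps of fixed size from $0$ cover $i\R$. Since $q_k(u)<1$ is an open condition, $q_k\to0$ locally uniformly in a set $\NN$ of the stated form.

For a product $\bT$ with imaginary arguments, cut the chain into $r$ blocks. Conjugation by the first factor removes $Y$ from the first auxiliary space within the last block. Conjugation by the second factor removes it from the second auxiliary space within the next block, and so on. Thus $\bT^{-1}Y\bT=1\otimes\tilde Y+o(1)$, where $\tilde Y$ is the normalized partial trace of the left side. The same holds for $\bT=T(u)$ with $u\in\NN$. In both cases,
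\[
\tr(\bT^{-1})\tr(Y\bT)=\sum_{a,b,c}Y_{ba}\,(\bT^{-1}E_{ca}\bT)_{cb}=\tilde Y+o(1).
\]
This gives (ii). It gives (i) with $Y=1$, since $T(u)^{-1}=T(-\bar u)^\dagger$.
\end{proof}

\section{Eigenvalues in the thermodynamic limit}\label{sec:eigen}
\subsection{Analytic structure}
By \eqref{eq:bound}, the joint eigenvalues $(\La_1,\dots,\La_{n-1})$ form a normal family on $S$. Write $\La=\La_1$, and let $\EE$ be the set of limit points, as $L\to\infty$, with $\La\not\equiv0$. By \eqref{eq:fusion}, the only other possible limit point is $0$. Momentum $p\in(-\pi,\pi]$ and energy $E$ are defined by
\[
e^{ip}=\La(0),\qquad E=-\La'(0)/\La(0).
\]

\begin{lemma}\label{lem:limits}
\textup{(i)} If a sequence of eigenvalues with $L\to\infty$, or of elements of $\EE$, converges in $S$ to an element of $\EE$, then it converges locally uniformly in $\NN$. If it converges in $S$ to $0$, its energies tend to $+\infty$.

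\textup{(ii)} Every $\La\in\EE$ extends meromorphically to $\C$, and
\begin{equation}\label{eq:func}
\La(u)\overline{\La(-\bar u)}=1,\qquad
\La_a(u)=\prod_{j=0}^{a-1}\La(u-a_-+j),\qquad
\prod_{j=0}^{n-1}\La(u+j)=1 .
\end{equation}

\textup{(iii)} A sequence in $\EE$ that converges in $S$ to a nonzero constant converges locally uniformly in $\C$.
\end{lemma}

\begin{proof}
(i) Take a disc centred on $i\R$ with closure in $\NN$. By Lemma~\ref{lem:local}(i), $\log|\La|$ is harmonic there, and is within $o(1)$ of its odd part $\ell$ under reflection in $i\R$. On the right half-disc, $\ell\le C$. Let $\ell_0$ be the odd harmonic function equal to $C$ on the right half-circle. Then $\ell_0-\ell$ is odd, and nonnegative on the right half-disc. By the boundary Harnack inequality, its size on compact sets, its value at a given point of the right half-disc, and its normal derivative at the centre are all comparable. So a nonzero limit in $S$ makes $\log|\La|$ locally bounded in the disc, and Vitali's theorem applies. At the centre $0$, the normal derivative is $E+O(1)$, which proves the second claim.

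(ii) The first relation holds in $\NN$, and continues $\La$ to $|\Re u|<n/2$. With $\La_n=1$, equations \eqref{eq:fusion} and \eqref{eq:adj} give
\begin{equation}\label{eq:rec}
\La_a(u+a_+)=\La_{a+1}(u+\tfrac a2)/\La(u),\qquad 1\le a<n,
\end{equation}
each on a nonempty strip. Suppose $\La$ is meromorphic for $-n/2<\Re u<b$, with $b\ge n/2$. Taking $a=n-1,\dots,1$ in turn continues $\La_a$ up to $\Re u<b+a_+$, hence $\La$ up to $b+1$. Iteration and reflection give the continuation to $\C$, and \eqref{eq:rec} gives \eqref{eq:func}.

(iii) By \eqref{eq:rec} and Vitali's theorem, each $\La_a$ tends to a nonzero constant in $S$. By (i) and reflection, $\La$ converges for $|\Re u|<n/2$. Each continuation step in (ii) preserves this convergence.
\end{proof}

By \eqref{eq:func}, $\La$ has period $n$ and modulus one on both sides of $S$. As a function of $\zeta=e^{ivu}$ it is an inner function of the upper half-plane, meromorphic on $\C^*$. The same holds for each $\La_a$. In particular $E\ge0$ on $\EE$, with equality only for constants. The sets $\{E\le c\}$ are compact by (i).

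\subsection{Low energies}
\begin{lemma}\label{lem:low}
As $(p,E)\to(0,0)$ in $\EE$,
\[
v|p|\le(1+o(1))E,\qquad \log\La(u_0)=ip\cos\alpha-(E/v)\sin\alpha+o(E).
\]
Moreover, $\sup_{E\ge c}|\La(u_0)|<1$ for every $c>0$.
\end{lemma}

\begin{proof}
By compactness and Lemma~\ref{lem:limits}(iii), $\La\to1$ locally uniformly in $\zeta\in\C^*$. So its zeros $\zeta_j$ leave every compact set. The canonical factorization of inner functions gives
\[
\zeta\partial_\zeta\log\La=i\Big(A_0\zeta+\frac{B_0}\zeta+\sum_j\frac{2\zeta\,\Im\zeta_j}{(\zeta-\zeta_j)(\zeta-\bar\zeta_j)}\Big),\qquad A_0,B_0\ge0 .
\]
On $|\zeta|=1$ this is $i(A\zeta+B/\zeta)+o(A+B)$, where $A\ge0$ collects $A_0$ and the large zeros, and $B\ge0$ collects the rest. Hence $E\sim v(A+B)$, and
\[
\log\La=\gamma+i(A\zeta-B/\zeta)+o(E),\qquad\gamma\to0 .
\]
Summing over the $n$th roots of unity and using \eqref{eq:func} gives $\gamma=o(E)$. So $p=A-B+o(E)$, and we set $\zeta=e^{i\alpha}$. Finally, if $|\La(u_0)|\to1$, all limit points are unimodular constants, so $E\to0$.
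\end{proof}

In particular, there are $c,p_0>0$ such that
\begin{equation}\label{eq:cone}
E\ge c|p|\quad\text{on }\EE\cap\{|p|\le p_0\}.
\end{equation}

\subsection{The leading eigenvalue}
\begin{prop}\label{prop:top}
As $L\to\infty$, $\La^0\to1$ in $S\cup\NN$. In particular $H\Om_L\to0$.
\end{prop}

\begin{proof}
It suffices to find a singlet eigenvalue whose modulus at $u=1/100$ tends to $1$. Every limit point of $\La^0$ then has modulus at least $1$ at this point, so it is constant, and $\La^0(0)=1$.

\emph{Bethe equations.} Put $M_k=(n-k)L/n$, $Q_0(w)=w^L$, $Q_n=1$, and
\[
Q_k(w)=\prod_{j=1}^{M_k}\big(w+\tfrac k2-i\lambda^k_j\big),\qquad
\chi_k(w)=w^L\,\frac{Q_{k-1}(w+1)\,Q_k(w-1)}{Q_{k-1}(w)\,Q_k(w)},
\]
where the $\lambda^k_j$ are real, and distinct for each $0<k<n$. Suppose that
\begin{equation}\label{eq:bethe}
Q_{k-1}(w+1)Q_k(w-1)Q_{k+1}(w)+Q_{k-1}(w)Q_k(w+1)Q_{k+1}(w-1)=0
\end{equation}
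at every root of $Q_k$. Then $\kappa(u)^{-L}\sum_{k=1}^n\chi_k(-u)$ is an eigenvalue of $t(u)$ on the singlets. This is the nested Bethe ansatz, and the existence of a nonzero eigenvector follows from two known results. By \cite[Prop.~4.7 and Lemma~4.8]{MV}, the polynomials $Q_{n-i}(w+i)$, $1\le i\le n$, are the discrete Wronskians of a complete flag in an $n$-dimensional space of polynomials. This space is the kernel of $\prod_{k=1}^n(1-w^{-L}\chi_ke^{-\partial_w})$. By \cite[Thm.~6.3 and Prop.~3.5]{MTV}, the coefficients of such an operator form a joint eigenvalue of the transfer matrices on the singular vectors of weight $(L/n,\dots,L/n)$.

Let $N_k(x)=\frac12\sum_j\sgn(x-\lambda_j^k)$, with $N_0=\frac L2\sgn x$ and $N_n=0$. Let $\mathsf K_l$ be the kernel with Fourier transform $e^{-l|\xi|/2}$, and set
\[
z_k=\mathsf K_1*(N_{k-1}+N_{k+1})-\mathsf K_2*N_k .
\]
Since all $M_k$ are even, \eqref{eq:bethe} says that $z_k(\lambda_j^k)\in\Z+\frac12$.

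\emph{A solution.} Let $N_k^\infty$ be the odd primitive of $L\rho_k$, where
\[
\rho_k(x)=\frac1n\,\frac{\sin(\pi k/n)}{\cosh vx-\cos(\pi k/n)},\qquad
\hat\rho_k(\xi)=\frac{\sinh((n-k)\xi/2)}{\sinh(n\xi/2)} .
\]
Put $D=N-N^\infty\in L^2(\R,\R^{n-1})$. Then $N-z=\mathcal AD$, where $\mathcal A$ is the convolution operator with symbol $1+e^{-|\xi|}-e^{-|\xi|/2}I$, and $I$ is the adjacency matrix of the path with $n-1$ vertices. We have $\sin^2(\pi/n)\le\mathcal A\le4$. The function $\aver{D,\mathcal AD}$ of the roots is continuous and coercive, so it has a minimizer.

At a minimizer, move one root $\lambda$ of level $k$ to the right, or to the left. The two one-sided derivatives give
\[
N_k(\lambda+)-\tfrac12\le z_k(\lambda)\le N_k(\lambda-)+\tfrac12 .
\]
So the roots are simple and solve \eqref{eq:bethe}. Comparison with the integer rounding of $N^\infty$ gives $\|D\|_2^2\le C\log L$.

\emph{Equidistribution.} Let $b=(\log L)/(10v)$. The first two derivatives of $z-N^\infty=(1-\mathcal A)D$ are $O(\sqrt{\log L})$. Hence $z_k'\ge cL^{9/10}$ and $|z_k''|\le CL$ on $[-b,b]$. The bound on $D$ forces a root of level $k$ in each of $[-b,1-b]$ and $[b-1,b]$. Between these two roots, $N_k$ is the integer nearest to $z_k$, so $N_k-z_k$ is a periodic function of $z_k$ with mean zero. Let $\phi$ and $\phi'$ decay exponentially. Integration by parts between the two roots, and the Cauchy--Schwarz inequality outside them, give
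\begin{equation}\label{eq:equi}
\int\phi\,(\mathcal AD)_k\to0 .
\end{equation}

\emph{The eigenvalue.} Let $u=1/100$. Each root contributes a factor at most $5$ to $\chi_k(-u)$, so $|\chi_k(-u)|\le4^{-L}$ for $k\ge2$. Also $|\chi_1(-u)|=(1-u)^L\exp\sum_jG(\lambda^1_j)$, where
\[
G(x)=\frac12\log\frac{x^2+(\frac12+u)^2}{x^2+(\frac12-u)^2}\ge0,\qquad
\hat G(\xi)=2\pi e^{-|\xi|/2}\,\frac{\sinh u\xi}\xi .
\]
The components of $\mathcal A^{-1}(G',0,\dots,0)$ have Fourier transforms proportional to $\hat\rho_k(\xi)\sinh u\xi$. They are therefore admissible in \eqref{eq:equi}, and $\int G'D_1\to0$. Thus $\sum_jG(\lambda_j^1)=L\int G\rho_1+o(1)$. Finally, by Malmst\'en's integral for $\log\Gamma$,
\[
\int G\rho_1=\int_0^\infty\frac{(e^{u\xi}-e^{-u\xi})(e^{-\xi}-e^{-n\xi})}{\xi\,(1-e^{-n\xi})}\,d\xi=\log\frac{\kappa(u)}{1-u}.\qedhere
\]
\end{proof}

\section{The spectral measure of the current}\label{sec:spectral}
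\subsection{The infinite chain}
Fix a free ultrafilter on the sequence of widths that defines $\mathbf P$. Let $\mathcal K$ be the Hilbert space ultraproduct of the spaces $V^{\otimes L}$, and let $\Om=(\Om_L)$. By Lemma~\ref{lem:limits}(i), $H$ is bounded below uniformly in $L$. So $U$, $(H+C)^{-1}$ and the $t_a(u)$, $u\in S$, define commuting normal operators on $\mathcal K$. Every point of their joint spectrum is a limit of joint eigenvalues. It is either an element of $\EE$, with $U=e^{ip}$ and $H=E$, or it has $\La=0$ and $E=\infty$.

Local operators of the infinite chain act on $\mathcal K$. Let $\HH$ be the closure of the vectors $A\Om$ with $A$ local. Since $[H,A]$ is bounded, $\HH$ lies in the spectral subspace of $\EE$.

An operator is \emph{almost local} if its distance to the operators on the sites $[-r,r]$ decays faster than every power of $r$. Write $A_x=U^xAU^{-x}$. By the Lieb--Robinson bound~\cite{LR}, $\tau_s(A)=e^{isH}Ae^{-isH}$ is almost local when $A$ is local, and so is its integral in $s$ against a rapidly decreasing function. In particular $U$ and $e^{isH}$ preserve $\HH$.

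A \emph{vacuum} is a unit vector $\Psi\in\HH$ with $U\Psi=\Psi$ and $H\Psi=0$. Its spectral measure is concentrated at $\La=1$, so $t_a(u)\Psi=\Psi$. By Proposition~\ref{prop:top}, $\Om$ is a vacuum. We allow other vacua so that we need not assume $\Om$ ergodic.

Fix a vacuum $\Psi$ and a Hermitian traceless $X$ with $\tr X^2=1$. The vectors $s_a(u)=t^X_a(u)\Psi$ are bounded, and \eqref{eq:cons} becomes
\[
(1-t_b(u'))\,s_a(u)=(1-t_a(u))\,s_b(u').
\]
Let $\mu$ be $|1-\La(n/4)|^{-2}$ times the spectral measure of $s_1(n/4)$, restricted to $\La\ne1$. It is a $\sigma$-finite measure. For bounded $G$ vanishing at $\La=1$,
\begin{equation}\label{eq:mu}
\aver{s_a(u),G\,s_b(u')}=\int\overline{(1-\La_a(u))}\,G\,(1-\La_b(u'))\,d\mu .
\end{equation}
Let $\sigma$ be the spectral measure of $X_1\Psi=s_1(0)$. The conservation law at $u=0$ gives
\begin{equation}\label{eq:sigma}
\sigma=|1-e^{ip}|^2\mu\qquad\text{on }\EE\setminus\{1\}.
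\end{equation}

\subsection{Shifts of the spectral parameter}
Regard $\mu$ as a measure on the compact space of all tuples of analytic functions on $S$ with $|\La_a|\le1$ and $\overline{\La_a(u)}=\La_{n-a}(\frac n2-\bar u)$.

\begin{prop}\label{prop:boost}
The measure $\mu$ is invariant under $\La\mapsto\La(\cdot+i\theta)$ for all real $\theta$.
\end{prop}

\begin{proof}
For $r\ge3$ and any types $a_1,\dots,a_r$, put
\[
F(u_1,\dots,u_r)=\int\prod_{j=1}^r(1-\La_{a_j}(u_j))\,d\mu .
\]
By \eqref{eq:mu}, $F$ is bounded and analytic on $S^r$. We claim that it extends analytically to the tube over
\[
B_r=\{x\in\R^r:\max(0,x_1,\dots,x_r)-\min(0,x_1,\dots,x_r)<n/2\},
\]
with $F(-\bar u)=\overline{F(u)}$. The set $B_r$ is the convex hull of $(0,\frac n2)^r$ and its opposite. By the edge-of-the-wedge theorem~\cite{Rud} and Bochner's tube theorem \cite[Thm.~2.5.10]{Hor}, it suffices to show that $F$ has a real boundary value on $i\R^r$, in the sense of distributions.

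Suppose first that all $a_j=1$. By \eqref{eq:adj} and \eqref{eq:mu}, $F$ is the limit of
\[
F_L(u)=-\Big\langle\Psi_L,\;t^X(u_1)\prod_{1<j<r}(1-t(u_j))\;t^X(u_r)\,\Psi_L\Big\rangle .
\]
This is a real combination of terms $\aver{\Psi_L,\tr(Y\bT)\Psi_L}$ with $Y$ Hermitian. For imaginary arguments, Lemma~\ref{lem:limits}(i) gives $(\tr\bT)\Psi_L-\Psi_L\to0$ locally uniformly. So $\Im F_L\to0$ there, by Lemma~\ref{lem:local}(ii). The $F_L$ are uniformly bounded on $\bar S^r$. Their integrals against a test function of $\Im u$ are thus uniformly Lipschitz in $\Re u$, and the boundary values pass to the limit.

Suppose the claim holds for all types up to $a\le n-2$. In each factor of type $a+1$, substitute one of the two identities
\[
\La_{a+1}(u)=\La(u\mp\tfrac a2)\,\La_a(u\pm\tfrac12),
\]
with the same sign in all factors. Expanding gives a real combination $F^\pm$ of functions already treated, at shifted arguments. It is analytic on a tube with a convex base, and this base contains $0$ because $(a+1)/2<n/2$. The shifted arguments lie in $S$ for a nonempty open set of $u\in S^r$, and there $F^\pm=F$. By convexity, $F^+$ and $F^-$ both continue $F$ to a neighbourhood of $i\R^r$, so they agree there. The induction hypothesis gives $\overline{F^+(-\bar u)}=F^-(u)$, which proves the claim.

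Now fix imaginary $u_j$, and consider $w\mapsto F(u_1+w,\dots,u_r+w)$. This function is bounded on $S$ and real on $\Re w=0$. It is also real on $\Re w=n/2$, by the claim for the types $n-a_j$. Hence it is constant. By analytic continuation, $F$ is invariant on $S^r$ under a common imaginary shift.

The functions $1-\La_a(u)$ separate points, and their family is closed under conjugation. By the Stone--Weierstrass theorem, $\mu$ and its shift agree after multiplication by $|1-\La(n/4)|^4$. This weight is positive for $\La\ne1$.
\end{proof}

From now on we restrict $\mu$ to $\EE\setminus\{1\}$, discarding the fixed point $\La=0$.

\subsection{Decomposition into orbits}\label{ssec:orbits}
\begin{lemma}
For $\mu$-almost every $\La$, the function $\zeta\mapsto\La$ is a nonconstant finite Blaschke product, equal to $1$ at $\zeta=0$ and $\zeta=\infty$.
\end{lemma}

\begin{proof}
The commutator of $R(u)$ with $X$ acting on the site is $O(1/|u|)$. So \eqref{eq:bound} gives $\|[t(u),X_1]\|\le C/(1+|u|)$ on $S$. Applying this to $\Psi$, we get
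\[
\int\!\!\int_S|\La(u)-1|^2\,d^2u\;d\sigma<\infty .
\]
For $\sigma$-almost every $\La$, therefore, $\La(\cdot+i\theta)\to1$ in $S$ as $\theta\to\pm\infty$. By \eqref{eq:sigma}, this holds $\mu$-almost everywhere on $\{p\ne0\}$. The set $\{p=0\}$ meets each orbit of the shifts in a countable set, so it is $\mu$-null by invariance and Fubini's theorem.

The set $\EE\cup\{0\}$ is closed and has full measure, so almost every orbit lies in $\EE$. By Lemma~\ref{lem:limits}(iii), the convergence to $1$ is uniform over a period in $\Re u$. The singularities at $\zeta=0$ and $\infty$ are thus removable.
\end{proof}

Write $\La_s$ for the function $\zeta\mapsto\La(e^s\zeta)$. Its momentum lifts to a function $p(s)$ that increases from $0$ to $2\pi d(\La)$, for an integer $d(\La)\ge1$. Its energy is $v\,p'(s)>0$. The set $\{p(0)=\pi\}$ is a Borel cross-section of the orbits. By invariance, it carries a measure $\nu$ such that
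\[
\mu=\int\nu(d\La)\int_\R\delta_{\La_s}\,ds .
\]
Changing variables from $s$ to $p$ gives
\begin{equation}\label{eq:mp}
E\,\mu=\int_{-\pi}^{\pi}\mm_p\,dp .
\end{equation}
Here $\mm_p$ puts mass $v$ on each of the $d(\La)$ points of momentum $p$ on the orbit of $\La$, and is then integrated against $\nu$. Its total mass does not depend on $p\neq0$. It is finite, since \eqref{eq:sigma} and a double commutator give the sum rule
\begin{equation}\label{eq:sumrule}
4\pi v\int d(\La)\,\nu(d\La)=\aver{X_1\Psi,HX_1\Psi}=-\aver{\Psi,(X_1-X_2)^2P_{12}\Psi}.
\end{equation}

Now let $p\to0$. On each orbit, exactly one of the points of momentum $p$ runs off to an end. Since $\La$ is rational, with nonzero derivative at that end, this point satisfies
\begin{equation}\label{eq:soft}
E/(v|p|)\to1 .
\end{equation}
We call it \emph{soft}. The energies of the other points, which we call \emph{hard}, tend to positive limits. The soft points have total mass $vk(\Psi)/4\pi^2$, where
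\[
k(\Psi)=4\pi^2\int d\nu .
\]

We record one more identity. By Cauchy's theorem, the integral of $1-\La$ against $d\zeta/\zeta$ is the same along all rays in the closed upper half-plane. Taking real parts and integrating against $\nu$ gives
\begin{equation}\label{eq:rotate}
2\int\Re(1-\La(u_0))\,d\mu=\int|1-e^{ip}|^2d\mu .
\end{equation}

\subsection{Spatial averages}
Let $A$ be almost local. The averages $A^{(\ell)}=\ell^{-1}\sum_{x=1}^\ell A_x$ converge on $\Om$ by the mean ergodic theorem, and they asymptotically commute with local operators. So they converge strongly on $\HH$ to an operator $\bar A$ that commutes with all local operators. Likewise $\delta\sum_xf(\delta x)A_x\to(\int f)\bar A$ strongly, for Schwartz $f$.

For local $A$, the energy of $A^{(\ell)}\Om$ is at most $\|[A^{(\ell)\dagger},[H,A^{(\ell)}]]\|=O(1/\ell)$. Hence $H\bar A\Om=0$, and $\bar A$ commutes with $U$ and $H$. Let $\zz$ be the abelian von Neumann algebra generated by the $\bar A$. The vector $\Om$ is separating for $\zz$, and every unit vector in $\zz\Om$ is a vacuum.

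\begin{lemma}\label{lem:coleman}
The average $\bar A$ depends only on the $SU(n)$-invariant part of $A$.
\end{lemma}

\begin{proof}
It suffices to show that $\bar B=0$ for $B=[\sum_xX_x,A]$ with $A$ local. Take $f_0\in C_c^\infty(-1,2)$ equal to $1$ near $[0,1]$, put $f=f_0-f_0(\cdot-3)$, and let $Y=\sum_xf(x/\ell)X_x$. For large $\ell$ we have $B^{(\ell)}=[Y,A^{(\ell)}]$. The coefficients of $Y$ sum to zero, so $Y\Om$ is orthogonal to the $U$-invariant vectors. It is bounded in $\ell$, by \eqref{eq:sigma}, \eqref{eq:mp} and \eqref{eq:cone}. In
\[
\aver{\bar B\Om,B^{(\ell)}\Om}=\aver{Y\Om,\bar B^\dagger A^{(\ell)}\Om}-\aver{A^{(\ell)\dagger}\bar B\Om,Y\Om},
\]
the vectors paired with $Y\Om$ converge in norm to invariant vectors. Hence $\bar B\Om=0$.
\end{proof}

Let $\Psi\in\zz\Om$ be a unit vector. By the lemma it is $SU(n)$-invariant, so $\mu$ does not depend on $X$. Also $\bar X=0$, so $\sigma$ has no atom at $\La=1$, and $\int|1-e^{ip}|^2d\mu=1/n$. In particular $\nu\ne0$. Summing $(X_1-X_2)^2$ over an orthonormal basis of matrices $X$ gives $2(n-P_{12})$. Since $d(\La)\ge1$, the sum rule \eqref{eq:sumrule} yields
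\begin{equation}\label{eq:kbound}
0<k(\Psi)\le\frac{n\,(1-n\aver{\Psi,P_{12}\Psi})}{n^2-1}\le\frac32 .
\end{equation}
The last step uses $P_{12}\ge-1$ if $n\ge3$, and $P_{12}+P_{23}\ge-1$ if $n=2$.

\section{The dual conservation law}\label{sec:dual}
\subsection{The two components of the current}
The continuity equation is
\[
i[H,X_x]=j_{x-1}(X)-j_x(X),\qquad j_x(X)=i[P_{x,x+1},X_{x+1}].
\]
We filter the high frequencies out of $j_x$. Let $\eta$ be smooth, even, nonincreasing on $\R_+$, equal to $1$ near $0$, and supported in $[-1,1]$. Let $\vartheta_\eps$ have Fourier transform $\eta(\cdot/\eps)$. Its $L^1$ norm does not depend on $\eps$. Put $j_x^\eps=\int\vartheta_\eps(s)\tau_s(j_x)\,ds$. For a Schwartz function $F:\R\to\mathfrak{sl}_n(\C)$, set
\[
\Jt(F)=\sum_xF(\delta x)_x,\qquad \Jx(F)=\frac1v\sum_xj_x^\eps(F(\delta x)),\qquad H_\delta=\frac H{v\delta}.
\]
We use the notation
\[
\hat F(\xi)=\int F(x)e^{i\xi x}dx,\qquad
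\|F\|^2=\frac1{4\pi^2}\int|\xi|\tr(\hat F^\dagger\hat F)\,d\xi,
\]
and write $\mathsf D$ for the multiplier $\xi$. Let $\mathcal S_0$ be the class of $F$ with $\hat F\in C_c^\infty(\R\setminus\{0\})$. For vectors, put $\|\phi\|_\pm=\|(1+H_\delta)^{\pm1/2}\phi\|$. The sign $\approx$ means that the difference vanishes under $\lim_{\eps\to0}\limsup_{\delta\to0}$. Terms $O(\delta)$ may depend on $\eps$.

\begin{prop}\label{prop:dual}
\textup{(i)} $\|\Jt(F)\Om\|^2\to k(\Om)\|F\|^2$ as $\delta\to0$.

\textup{(ii)} $\limsup_\delta\|\Jx(F)\Om\|_-\le C\|F\|_{L^2}$, with $C$ independent of $\eps$.

\textup{(iii)} If $F\in\mathcal S_0$, then $\big\|\Jx(F)\Om+\Jt(\sgn(\mathsf D)F)\,\Om\big\|_-\approx0$.
\end{prop}

\begin{proof}
By invariance we may take $F=fX$. Since $\bar\jmath=0$, the continuity equation gives $j_0\Om=iE(e^{-ip}-1)^{-1}X_0\Om$. Up to an error $O(\delta^\infty)$, smearing multiplies a vector by $\delta^{-1}\hat f(p/\delta)$. Put $p=\delta\xi$. By \eqref{eq:sigma} and \eqref{eq:mp}, the three squared norms are, up to $o(1)$, of the form $\int|\hat f(\xi)|^2\int G\,d\mm_p\,d\xi$, with $G$ equal to
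\[
\frac{|1-e^{ip}|^2}{\delta E},\qquad
\frac{\eta(E/\eps)^2E}{v^2(\delta+E/v)},\qquad
\frac{\big|\eta(E/\eps)E/v-|p|+O(p^2)\big|^2}{E\,(\delta+E/v)}
\]
respectively. The second function is at most $1/v$, which gives (ii). For the other two, the region $|p|>p_0$ is negligible, and \eqref{eq:cone} allows dominated convergence. By \eqref{eq:soft}, the first tends to $|\xi|/v$ at soft points and to $0$ at hard points. The third tends to $0$ at soft points and to $\eta(E/\eps)^2/v$ at hard points, and this last contribution vanishes as $\eps\to0$.
\end{proof}

Statement (iii) is the dual conservation law on the ground state. Put $J_\pm=\frac12(\Jt\pm\Jx)$. Then (iii) says that $\|J_+(F)\Om\|_-\approx0$ when $F$ extends analytically to the lower half-plane, and that $\|J_-(F)\Om\|_-\approx0$ when $F$ extends to the upper half-plane.

\subsection{The Ward identity}
A \emph{loop} is a smooth map $g:\R\to SU(n)$ equal to $1$ outside a compact set. It acts on the chain by the unitary operator $\pi_\delta(g)=\bigotimes_xg(\delta x)$.

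\begin{lemma}\label{lem:schwinger}
There is a Hermitian $K\in\zz$, with $\aver{\Psi,K\Psi}=k(\Psi)$ for all unit vectors $\Psi\in\zz\Om$, such that
\[
\pi_\delta(g)^{-1}\Jx(F)\,\pi_\delta(g)\,\Om\approx\Jx(g^{-1}Fg)\,\Om-\frac i\pi\Big(\int\tr(Fg'g^{-1})\Big)K\Om .
\]
\end{lemma}

\begin{proof}
Around the site $x$, write $g(\delta y)$ as $g(\delta x)$ times $1+\delta(y-x)(g^{-1}g')(\delta x)+O(\delta^2(y-x)^2)$. The operator $j_x^\eps$ is almost local and $SU(n)$-covariant. Hence
\[
\pi_\delta(g)^{-1}\Jx(F)\pi_\delta(g)=\Jx(g^{-1}Fg)+\delta\sum_x\Sigma_x(g^{-1}Fg,g^{-1}g')+O(\delta),
\]
with the arguments evaluated at $\delta x$, where $\Sigma(A,B)=v^{-1}[j_0^\eps(A),\sum_yyB_y]$ is almost local. By Lemma~\ref{lem:coleman}, $\bar\Sigma$ is an invariant bilinear form. So $\bar\Sigma(A,B)=-\frac i\pi\tr(AB)K_\eps$ for some $K_\eps\in\zz$.

To find $K_\eps$, let $F$ be $\hh$-valued, and put $F'_\delta=(F(\cdot+\delta)-F)/\delta$. The same expansion shows that $i[\Jx(F'_\delta),\Jt(F)]$ tends strongly to $\frac1\pi K_\eps\int\tr F'^2$. On the other hand, $\Jx(F'_\delta)\Psi=i\eta(H/\eps)H_\delta\Jt(F)\Psi$. So the expectation of this commutator in $\Psi$ is
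\begin{equation}\label{eq:fsum}
2\aver{\Jt(F)\Psi,\eta(H/\eps)H_\delta\Jt(F)\Psi}\longrightarrow\frac{4\pi}v\int\tr F'^2\;\lim_{p\to0}\int\eta(E/\eps)\,d\mm_p .
\end{equation}
As $\eps\to0$ only the soft points remain, so $\aver{\Psi,K_\eps\Psi}$ decreases to $k(\Psi)$. This holds for all $\Psi\in\zz\Om$, so $K_\eps$ decreases strongly to a limit $K$.
\end{proof}

By \eqref{eq:kbound}, the spectral measure $\varrho$ of $K$ in $\Om$ is carried by $(0,\frac32]$.

We recall some facts on Toeplitz operators~\cite{BS,Wid}, moved from the circle to the line by the Cayley map. Let $\Pi_\pm$ be the projections on the Hardy spaces of the upper and lower half-planes. On the range of $\Pi_+$, put
\[
\mathsf T(g)=\Pi_+g\,\Pi_+,\qquad \DD(g)=\det\big(\mathsf T(g)\mathsf T(g)^\dagger\big)\in[0,1].
\]
If $\DD(g)\ne0$, there are factorizations $g=g_+g_-=\tilde g_-\tilde g_+$. The factors are smooth on $\R\cup\{\infty\}$, equal to $1$ at $\infty$, and analytic and invertible in the half-plane indicated by the sign. Along a smooth path of such loops, Widom's formula is
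\[
\frac d{dt}\log\DD(g)=\Theta_g(\dot gg^{-1}),\qquad
\Theta_g(F)=\frac1{2\pi i}\int\tr\big(F\,(g_+'g_+^{-1}-\tilde g_-'\tilde g_-^{-1})\big).
\]
For $\hh$-valued $F$, one has $\DD(e^{iF})=e^{-\|F\|^2/2}$.

\begin{prop}\label{prop:ward}
Let $g_t$, $0\le t\le t_1$, be a smooth path of loops with $g_0=1$ and $\DD(g_t)\ne0$. Then $\aver{\Om,\pi_\delta(g_{t_1})\Om}\to\int\DD(g_{t_1})^k\varrho(dk)$ as $\delta\to0$.
\end{prop}

\begin{proof}
Fix $g=g_t$ and $Z\in\zz$, and write $[A]=\aver{\Om,ZA\,\pi_\delta(g)\Om}$. The norms $\|\pi_\delta(g)^{\pm1}\Om\|_+$ are bounded. Indeed, conjugation changes $O(1/\delta)$ terms of $H$, and the first order in $\delta$ of each change has zero expectation by invariance. By Proposition~\ref{prop:dual}, $\limsup_\delta|[J_\pm(F)]|\le C\|F\|_{H^{1/2}}$, uniformly in $\eps$. We may therefore use test functions in the Sobolev space $H^{1/2}$, approximating them from $\mathcal S_0$ within their Hardy space.

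Given a Schwartz function $F$, write $F=F_1+F_2$, where
\[
F_1=g_+\,\Pi_+(g_+^{-1}Fg_+)\,g_+^{-1},\qquad F_2=g_+\,\Pi_-(g_+^{-1}Fg_+)\,g_+^{-1}.
\]
The function $F_1^\dagger$ is analytic in the lower half-plane, so $[J_+(F_1)]\approx0$. The function $g^{-1}F_2g$ is also analytic there. Moving $J_+(F_2)$ through $\pi_\delta(g)$ with Lemma~\ref{lem:schwinger}, we get
\[
[J_+(F)]\approx\frac{[K]}{2\pi i}\int\tr(F_2\,g'g^{-1})=\frac{[K]}{2\pi i}\int\tr(F\,g_+'g_+^{-1}).
\]
The equality holds because a product of two functions from the same Hardy space has integral zero. The same argument for $J_-$ uses the other factorization and has the opposite sign. Adding the two,
\[
[\Jt(F)]-\Theta_g(F)\,[K]\to0\qquad\text{as }\delta\to0,
\]
where $\eps$ no longer appears.

Take $Z_t=(\DD(g_{t_1})/\DD(g_t))^K$. Since $\frac d{dt}\pi_\delta(g)=\Jt(\dot gg^{-1})\pi_\delta(g)$, the derivative of $\aver{\Om,Z_t\pi_\delta(g_t)\Om}$ is bounded and tends to zero. Integrating it proves the claim.
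\end{proof}

\subsection{The stiffness}
\begin{prop}\label{prop:level}
We have $K=1$.
\end{prop}

\begin{proof}
Let $b:\R\to U(1)$ be smooth, equal to $1$ outside a compact set, and of winding number one. Put $F=bE_{12}+\bar bE_{21}$ and $g_t=e^{itF}e^{-itF(\infty)}$. These are loops, and $g_{t+\pi}=g_t$. Since $\Om_L$ is a singlet, $\aver{\Om_L,\pi_\delta(g_t)\Om_L}$ is the characteristic function of $\sum_xF(\delta x)_x$. So $\aver{\Om,\pi_\delta(g_t)\Om}$ is a $\pi$-periodic characteristic function.

We have $\DD(g_t)=\det(1-B\sin^2t)$, where
\[
B=\big(1-\mathsf T(b)\mathsf T(b)^\dagger\big)\oplus\big(1-\mathsf T(b)^\dagger\mathsf T(b)\big)
\]
is a positive trace class contraction. The operator $\mathsf T(b)$ has index $-1$, so by Coburn's lemma the eigenvalue $1$ of $B$ is simple. Thus $\DD(g_t)$ is $\cos^2t$ times a positive analytic function of $\cos^2t$.

By Proposition~\ref{prop:ward}, the characteristic functions converge for $|t|<\pi/2$ to $\int\DD(g_t)^k\varrho(dk)$. The corresponding laws are therefore tight. Let $\Phi$ be the characteristic function of a limit point. A characteristic function that is analytic at $0$ is analytic on $\R$. Moreover $\Phi$ is even and $\pi$-periodic, hence even about $\pi/2$. Near that point it is an analytic function of $w=\DD(g_t)$, so
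\[
\int w^k\varrho(dk)=c_0+c_1w+O(w^2)\qquad\text{as }w\downarrow0 .
\]
Since $\varrho$ is carried by $(0,\frac32]$, we have $c_0=0$. Dividing by $w$ shows that $\varrho((0,1))=0$ and $c_1=\varrho(\{1\})$. The remainder is at least $\varrho((1,\frac32])\,w^{3/2}$, so $\varrho=\delta_1$.
\end{proof}

For $\hh$-valued $F$, put $W(F)=e^{i\Jt(F)}$. Propositions~\ref{prop:ward} and~\ref{prop:level} give
\begin{equation}\label{eq:onerow}
\aver{\Om,W(F)\Om}\to e^{-\|F\|^2/2}
\end{equation}
when $F$ has compact support. Proposition~\ref{prop:dual}(i) extends this to Schwartz $F$.

\section{The continuum limit}\label{sec:continuum}
\subsection{Evolution of exponentials}
\begin{prop}\label{prop:evol}
Let $F\in\mathcal S_0$ be $\hh$-valued. For $t\ge0$, put $F_t=e^{-t|\mathsf D|}F$ and $c_t=\exp\frac12(\|F_t\|^2-\|F\|^2)$. Then
\[
\big\|e^{-tH_\delta}W(F)\Om-c_tW(F_t)\Om\big\|\to0\qquad\text{as }\delta\to0 .
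\]
\end{prop}

\begin{proof}
Put $Y(F)=\int\vartheta_\eps(s)\tau_s(\Jt(F))\,ds$, so that $i[H_\delta,Y(F)]=\Jx(F'_\delta)$.

Call a family of operators a \emph{mean} if, up to $O(\delta)$ in norm, it is a finite sum of terms $\delta\sum_xf(\delta x)A_x$. Here $f$ is Schwartz, and $A$ is almost local and invariant under the diagonal subgroup of $SU(n)$. A mean is bounded, and converges strongly to an element of $\zz$. Its commutator with another mean, or with $\Jt(G)$ for $\hh$-valued $G$, is $O(\delta)$.

Integrating the continuity equation in time shows that $Y(F)-\Jt(F)$ is a mean. Its densities transform in the adjoint representation, so its limit is $0$ by Lemma~\ref{lem:coleman}. It follows that $Y(F)$ commutes up to $O(\delta)$ with means and with every $Y(G)$. By Duhamel's formula, $e^{iY(F)}\Om-W(F)\Om\to0$.

The operator $M=i[\Jx(F'_\delta),Y(F)]$ is also a mean, so
\[
e^{-iY(F)}H_\delta\,e^{iY(F)}=H_\delta+\Jx(F'_\delta)+\tfrac12M+O(\delta).
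\]
The expectation of $M$ in $\Psi\in\zz\Om$ is given by \eqref{eq:fsum} with $\eta^2$ in place of $\eta$. Its limit thus lies between $\frac1\pi\int\tr F'^2$ and $K_\eps$ times this number. Hence $M\Om\approx\frac1\pi(\int\tr F'^2)\Om$.

Let $\phi_t=c_te^{iY(F_t)}\Om$. Since $\dot c_t/c_t=-\frac1{2\pi}\int\tr F_t'^2$, the scalar terms cancel, and
\[
\dot\phi_t+H_\delta\phi_t=c_te^{iY(F_t)}r_t,\qquad
\big\|r_t-\Jx(F_t')\Om+i\Jt(|\mathsf D|F_t)\Om\big\|_-\approx0 .
\]
By Proposition~\ref{prop:dual}(iii), $\|r_t\|_-\approx0$. All bounds are uniform for bounded $t$.

It remains to control $e^{iY}$ in the norm $\|\cdot\|_-$, uniformly in $\eps$. Expanding the inequality $W(\mp F)H_\delta W(\pm F)\ge0$ bond by bond gives $\mp i[H_\delta,\Jt(F)]\le H_\delta+C$. Averaging in time,
\[
\pm i[H_\delta,Y(F)]\le\|\vartheta_\eps\|_1(H_\delta+C).
\]
By Gronwall's lemma, $e^{\pm iY(F)}$ is bounded for $\|\cdot\|_+$, uniformly in $\delta$ and $\eps$. By duality the same holds for $\|\cdot\|_-$. The difference $\psi_t=\phi_t-e^{-tH_\delta}\phi_0$ therefore satisfies
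\[
\frac d{dt}\|\psi_t\|^2\le-2\aver{\psi_t,H_\delta\psi_t}+C\|\psi_t\|_+\|r_t\|_-\le\|\psi_t\|^2+C'\|r_t\|_-^2 .
\]
So $\psi_t\approx0$, which proves the claim.
\end{proof}

\subsection{Correlations between rows}
The spectral measure of $W(F)\Om$ is tight in the variables $(p/\delta,E/\delta)$. Indeed, $\|W(F)\Om\|_+$ is bounded, and
\[
\|(U-1)W(F)\Om\|\le\|\Jt(F(\cdot-\delta)-F)\Om\|=O(\delta).
\]
Let $N\delta\to y\ge0$. By Lemma~\ref{lem:low}, $t(u_0)^N$ acts on this vector as $U^{\lfloor N\cos\alpha\rfloor}e^{-y\sin\alpha\,H_\delta}$, up to $o(1)$. Put $\PP_yF=F_{y\sin\alpha}(\cdot-y\cos\alpha)$. Proposition~\ref{prop:evol} gives
\begin{equation}\label{eq:rowW}
t(u_0)^NW(F)\Om-c_{y\sin\alpha}W(\PP_yF)\Om\to0 .
\end{equation}
Only soft points contribute to $\Jt(F)\Om$ in the limit, so Lemma~\ref{lem:low} and \eqref{eq:soft} also give
\begin{equation}\label{eq:rowJ}
t(u_0)^N\Jt(F)\Om-\Jt(\PP_yF)\Om\to0 .
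\end{equation}

The operator $\Jt(F)$, placed on the row $\lfloor y/\delta\rfloor$, is the random variable
\[
A_y(F)=\sum_x\tr\Big(F(\delta x)\big(h(x,\lfloor y/\delta\rfloor)-h(x-1,\lfloor y/\delta\rfloor)\big)\Big).
\]
By Proposition~\ref{prop:top}, formula \eqref{eq:markov} holds under $\mathbf P$ with $\Om$ and $t(u_0)$, which is a contraction on $\mathcal K$. Apply \eqref{eq:rowW} and $W(F)W(G)=W(F+G)$ repeatedly, and finish with \eqref{eq:onerow}. We find that any finite family of variables $A_y(F)$, with $F\in\mathcal S_0$, converges to a centred Gaussian family. For $y\ge y'$, the limiting covariance of $A_y(F)$ and $A_{y'}(G)$ is
\[
\frac1{4\pi^2}\int|\xi|\,e^{(y-y')(i\xi\cos\alpha-|\xi|\sin\alpha)}\tr(\hat F^\dagger\hat G)\,d\xi .
\]
Let $\Phi$ be the Gaussian field of Theorem~\ref{th:gff}. Up to an additive constant, $-\log|x+ib|=\frac12\int e^{i\xi x-|\xi b|}d\xi/|\xi|$. So this is the covariance of the variables $\int\tr\big(F(x)\,\partial_x\Phi(x-ye^{-i\alpha})\big)dx$.

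By Proposition~\ref{prop:dual}(i), the second moments converge too, so the squares $A_y(F)^2$ are uniformly integrable. Lemma~\ref{lem:low} and \eqref{eq:mp} also give
\begin{equation}\label{eq:cont}
\mathbf E|A_y(F)-A_{y'}(F)|^2\le C(|y-y'|+\delta).
\end{equation}

\subsection{A variance bound}
The variables $A_y(F)$ do not see a constant added to the heights in one row. We must therefore control the vertical increments separately.

Fix $X\in\hh$ with $\tr X^2=1$, and consider the stationary increments of $\tr(Xh)$. By symmetry between the colours, each has mean $0$ and variance $1/n$. By \eqref{eq:markov} and \eqref{eq:sigma}, the horizontal increments have spectral measure $|1-e^{ip}|^2\gamma(dp,dq)$ on the two-dimensional torus, where $\gamma$ is the image of
\[
\frac{1-|\La(u_0)|^2}{|1-\La(u_0)e^{-iq}|^2}\;\mu(d\La)\,\frac{dq}{2\pi}
\]
under $(\La,q)\mapsto(p,q)$. The increments are curl-free, so on $\{p\ne0\}$ the vertical ones have spectral measure $|1-e^{iq}|^2\gamma$. The mass of this measure is $2\int\Re(1-\La(u_0))\,d\mu$, which is $1/n$ by \eqref{eq:rotate}. This is the whole variance, so the vertical increments have no spectral mass on $\{p=0\}$. Hence
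\[
\mathbf E\Big(\sum\phi\,\tr(Xh)\Big)^2=\int|\hat\phi|^2d\gamma
\]
for every real, rapidly decreasing $\phi$ on $\Z^2$ with sum zero.

The measure $\gamma$ is finite away from the origin. Near the origin, Lemma~\ref{lem:low} gives $1-|\La(u_0)|^2\le CE$ and $|1-\La(u_0)e^{-iq}|\ge c(|p|+|q|)$. By \eqref{eq:mp}, the density of $\gamma$ there is at most $C/(p^2+q^2)$. Consequently, for Schwartz $\varphi$ with integral zero,
\begin{equation}\label{eq:var}
\limsup_{\delta\to0}\mathbf E\,h^\delta(\varphi)^2\le C\int_{\R^2}\frac{|\hat\varphi(\xi)|^2}{|\xi|^2}\,d^2\xi .
\end{equation}

\subsection{Proofs of the theorems}
\begin{proof}[Proof of Theorem~\ref{th:gff}]
Use the coordinates $(x,y)$, in which $d^2z=\sin\alpha\,dx\,dy$. Let $\varphi=F'(x)\beta(y)$, with $F\in\mathcal S_0$ $\hh$-valued and $\beta\in C_c^\infty(\R)$. Summation by parts gives
\[
h^\delta(\varphi)=-\sin\alpha\int\beta(y)A_y(F)\,dy .
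\]
By \eqref{eq:cont}, Riemann sums approximate this integral in $L^2$, uniformly as $\delta\to0$. So the theorem holds for finite sums of such functions.

These sums are dense for the norm on the right of \eqref{eq:var}. To see this, first cut $\hat\varphi$ off to a compact set of nonzero horizontal frequencies. There the norm is dominated by the $L^2$ norm, and we approximate by tensor products. The bound \eqref{eq:var} holds for $\Phi$ as well, so the theorem follows for all $\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:dual}]
Let $\mathcal F$ be generated by the height differences in $\{y\ge0\}$, and let $y<0$. By the Markov property, $\mathbf E[A_y(F)\,|\,\mathcal F]$ is represented by the vector $t(u_0)^N\Jt(F)\Om$, with $N=-\lfloor y/\delta\rfloor$. By \eqref{eq:rowJ}, it differs from $A_0(\PP_{-y}F)$ by $o(1)$ in $L^2$. In the Gaussian limit, the latter is the orthogonal projection of $A_y(F)$ on the variables of the row $0$.

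It follows that $\|\mathbf E[h^\delta(\varphi)\,|\,\mathcal F]\|_2$ converges to the norm of the projection of $\Phi(\varphi)$ on that row. This holds first for the sums used above, with each $\beta$ supported in $\{y<0\}$. By \eqref{eq:var}, it then holds for all test functions of integral zero supported in $\{\Im z<0\}$. For $\varphi=\Delta\psi$ the projection vanishes, since the covariance of $\Phi(\Delta\psi)$ with $\Phi$ is a multiple of $\psi$.
\end{proof}

\section{Conclusions}\label{sec:concl}
For the local currents of the rational models, the dual equation discussed in~\cite{IWWZ} holds in the continuum limit. Together with the lattice conservation law, it determines the law of the height field. The angle $\alpha=2\pi u_0/n$ of the rhombi comes from the period of the limiting eigenvalues, and the stiffness comes from the non-abelian symmetry.

Our results concern the plane states obtained from balanced tori. They do not cover domains with a boundary, and they do not give convergence of the two-coloured loops of a honeycomb colouring, which are expected to become $\mathrm{CLE}_4$. The proof also relies on the unitarity of $R(u)$ for imaginary $u$. This property is not available for the critical trigonometric models of higher rank, which include the fully packed loop models with loop weight below $2$.

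\end{document}
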